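# Partial regularity and the endpoint Serrin criterion for the 3D Navier–Stokes equations with rough transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Caffarelli–Kohn–Nirenberg theorem, with a logarithmic improvement, for the periodic three-dimensional Navier–Stokes equations with transport noise. We also prove the Escauriaza–Seregin–Šverák criterion for these equations, in $L^3$ and in all critical Besov spaces with finite indices. The noise may have any positive Hölder regularity in space, so rough Kraichnan noise is included. Both proofs use a localized stochastic Lagrangian transformation.

## 1. Introduction

On $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, with Leray projection $\mathbb P$, consider
$$
du=\Big[\Delta u-\mathbb P\operatorname{div}(u\otimes u)+\tfrac\kappa2\mathcal L_k\mathcal L_ku\Big]dt-\mathcal L_ku\,dW^k,\qquad \mathcal L_ku=\mathbb P(\sigma_k\cdot\nabla u+\mu_ku).\tag{1.1}
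$$
The index $k\ge1$ is summed. The $W^k$ are independent Brownian motions for a filtration $(\mathcal F_t)$ satisfying the usual conditions. The case $\kappa=1$ is Stratonovich noise, and $\kappa=0$ is Itô noise.

The vector fields $\sigma_k$ and the matrix fields $\mu_k$ are deterministic and independent of time. For some $\gamma\in(0,1)$ and $\nu>0$ we assume
$$
\operatorname{div}\sigma_k=0,\quad \sigma\in C^\gamma(\mathbb T^3;\ell^2),\quad \mu\in L^\infty(\mathbb T^3;\ell^2),\quad a:=I-\tfrac{1-\kappa}2\sigma_k\otimes\sigma_k\ge\nu I .
$$
The last condition is automatic for Stratonovich noise. The assumptions cover rough Kraichnan noise and Lie transport noise.

### Previous results

Without noise, Caffarelli, Kohn and Nirenberg [6] proved that the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. Choe and Lewis [8] gained a small power of a logarithm. Lei and Ren [16] reached the gauge $r|\log r|$ and noted that a further factor $\log\log|\log r|$ is allowed. Escauriaza, Seregin and Šverák [11] proved regularity under an $L^\infty_tL^3_x$ bound. Their theorem was extended to critical Besov spaces in [13, 5].

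Flandoli and Romito [12] proved the Caffarelli–Kohn–Nirenberg theorem for *additive* noise. Chen and Dong [7] constructed suitable martingale solutions for linear multiplicative noise.

For transport noise, the best partial regularity result I know is due to Agresti [1]. It bounds by $1/2$ the dimension of a probabilistically defined set of singular *times*, and it does not localize singularities in space. Agresti [2] also proved that a suitably chosen transport noise prevents blow-up with high probability. For general transport noise, Agresti and Veraar [3] proved local well-posedness in critical spaces and Serrin criteria. They list a refined endpoint Serrin criterion as an open problem [4, Problem 11].

### Suitable solutions

Write $\Pi[F]=\Delta^{-1}\operatorname{div}\operatorname{div}F$ and
$$
\begin{gathered}
p=-\Pi[u\otimes u],\qquad p_k=\Pi[u\otimes\sigma_k],\qquad g_k=\mathcal L_ku,\\
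h_k=\sigma_k\cdot\nabla u-g_k=\nabla p_k-\mathbb P(\mu_ku),\qquad \pi=\Pi[g_k\otimes\sigma_k],\qquad f=\mathbb P(\mu_kg_k).
\end{gathered}
$$
Then $\mathcal L_k\mathcal L_ku=\sigma_k\cdot\nabla g_k-\nabla\pi+f$. For a regular solution, Itô's formula gives
$$d\int|u|^2\chi=D(\chi)\,dt+G_k(\chi)\,dW^k,\qquad G_k(\chi)=-2\int u\cdot g_k\,\chi .$$
After substituting $\sigma_k\cdot\nabla u=g_k+h_k$, the drift is
$$
\begin{aligned}
D(\chi)=\int\Big[&|u|^2\Delta\chi-2a^{ij}\partial_iu\cdot\partial_ju\,\chi+(|u|^2+2p+\kappa\pi)\,u\cdot\nabla\chi-\kappa(u\cdot g_k)\,\sigma_k\cdot\nabla\chi\\
&+\big(\kappa f\cdot u-(2-\kappa)g_k\cdot h_k-(1-\kappa)|h|^2\big)\chi\Big].
\end{aligned}\tag{1.2}
$$

**Definition.** Let $\tau\le\infty$ be a stopping time. A progressively measurable, divergence-free process $u$ is a *suitable solution with lifetime $\tau$* if the following hold.

1. Almost surely, $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for all $T<\infty$, and $u(t)=0$ for $t\ge\tau$.
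2. On $[0,\tau)$, $u$ is weakly continuous in $L^2$ and satisfies (1.1) when tested against smooth fields.
3. For every smooth $\chi\ge0$, almost surely, the function
$$t\mapsto\int|u(t)|^2\chi-\int_0^tD(\chi)\,ds-\int_0^tG_k(\chi)\,dW^k$$
has nonpositive distributional derivative on $(0,\infty)$.

A point of $(0,\infty)\times\mathbb T^3$ is *regular* if $u$ is essentially bounded near it. The other points form the closed random set $S$.

### New results

Let $\mathcal P^\Phi$ be the Hausdorff measure with gauge $\Phi$, defined using the ordinary cylinders $(t-r^2,t+r^2)\times B_r(x)$. Put
$$\ell(r)=\max\{e,\log(1/r)\},\qquad \Lambda(r)=(\log\ell(r))^{1/2},\qquad \Phi(r)=r\,\ell(r)\Lambda(r).$$

**Theorem 1.** (a) For every divergence-free $u_0\in L^2(\mathbb T^3)$ there is, on some stochastic basis, a suitable solution with $\tau=\infty$ and $u(0)=u_0$.

(b) Every suitable solution satisfies $\mathcal P^\Phi(S)=0$ almost surely. In particular, $S$ has zero one-dimensional parabolic Hausdorff measure.

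**Theorem 2.** Let $u$ be a suitable solution. Almost surely the following holds. If $0<t_1<t_0\le\tau$, $t_0<\infty$, and
$$\operatorname*{ess\,sup}_{t_1<t<t_0}\|u(t)\|_{B^{3/q-1}_{q,m}(\mathbb T^3)}<\infty\quad\text{for some }1\le q,m<\infty,$$
then every point of $\{t_0\}\times\mathbb T^3$ is regular. Since $L^3\subset B^0_{3,3}$, a bound in $L^\infty(t_1,t_0;L^3)$ suffices.

**Corollary 3.** Let $\mu=0$, and let $(u,\tau)$ be the maximal strong solution of (1.1) from [3, Theorem 2.4]. Almost surely on $\{\tau<\infty\}$,
$$\limsup_{t\uparrow\tau}\|u(t)\|_{L^3}=\limsup_{t\uparrow\tau}\|u(t)\|_{B^{3/q-1}_{q,m}}=\infty\qquad\text{for all }1\le q,m<\infty .$$

To my knowledge, Theorem 1(b), Theorem 2 and Corollary 3 are new even for smooth nonconstant $\sigma$. The gauge $\Phi$ is also slightly larger than those stated in [16] for the deterministic equation. We do not treat the whole space or domains with boundary.

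### The method

The starting point is the stochastic Lagrangian transformation that Del Sarto, Hieber and Zöchling [10] use for a compressible free-boundary problem. In coordinates that move with the noise, the transport noise disappears and one can argue pathwise.

For Hölder coefficients there need not be a flow of diffeomorphisms. We therefore make a separate transformation at each space-time point, freezing $\sigma$ there. At scale $r$, the remaining noise is smaller than the main terms by a power of $r$. Controlling it at all points simultaneously costs only a logarithm. This is Proposition 5.

Several deterministic ideas are also used. Heat-kernel test functions go back to Scheffer and [6], and cylinders following a flow appear in [20]. Gradient exponents below $2$ are used in [8, 16]. Section 6 follows the blow-up strategy of [11], and its first step adapts [17].

**Conventions.** Fix $T\in\mathbb N$ and let $Z_T=(1/T,T)\times\mathbb T^3$. The radii $r,\rho$ are dyadic numbers in $(0,1]$. Balls in $\mathbb T^3$ are geodesic, so balls of radius at least $1$ equal $\mathbb T^3$. Constants $C$, and those implicit in $\lesssim$, are deterministic. The letter $K$ denotes finite random constants independent of the point and the radius.

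## 2. Cylinders that follow the noise

Let $\xi_t(x)=\sigma_k(x)W^k_t$, and extend $u$ and $\xi$ by zero to $t<0$. The field $\xi$ is Gaussian, and its rectangular increments have variance at most $C|t-s||x-y|^{2\gamma}$. By Kolmogorov's criterion, almost surely
$$\xi\in C^{1/2-\gamma/16}\big([0,T];C^{\gamma/2}(\mathbb T^3)\big).\tag{2.1}$$

For $z=(t_0,x_0)\in Z_T$ define
$$x_z(t)=x_0+\xi_t(x_0)-\xi_{t_0}(x_0),\qquad Q_r(z)=\{(t,x):t_0-r^2<t<t_0,\ x\in B_r(x_z(t))\}.$$
We write $\bar F_r(t)$ for the mean of $F(t)$ over $B_r(x_z(t))$. In mixed norms the time exponent is written first.

Set $\eta=\gamma/8$ and $\alpha=1-\eta$, and define
$$
\begin{aligned}
N(z,r)&=r^{-1/2}\big(\|u\|_{L^\infty L^2(Q_r)}+\|\nabla u\|_{L^2(Q_r)}\big),& X(z,r)&=\max_{\rho\ge r}\,(r/\rho)^\alpha\big(N(z,\rho)+\rho\big),\\
\omega(z,r)&=r^{-1}\|u-\bar u_r\|_{L^2L^3(Q_r)},& \Omega(z,r)&=\sum_{\rho\ge r}(r/\rho)\,\omega(z,\rho),
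\end{aligned}
$$
$$Y(z,r)=r^{-2}\int_{Q_r}\big(\big||u|^2-|\bar u_r|^2\big|+|p-\bar p_r|\big)|u| .$$
We omit $z$ when it is fixed. The definitions give, for $r\le\rho$,
$$r\le X(r)\le Kr^{-1/2},\qquad (r/\rho)^\alpha X(\rho)\le X(r)\le(\rho/r)^{1/2}X(\rho).\tag{2.2}$$
The Sobolev–Poincaré inequality gives $\omega\lesssim N$. Since $\alpha<1$, it follows that $\Omega\lesssim X$.

**Lemma 4.** With $X=X(r)$ and $\Omega=\Omega(r)$,
$$\|g\|_{L^2(Q_r)}+\|f\|_{L^2(Q_r)}\lesssim r^{1/2}X,\qquad \|h\|_{L^2(Q_r)}+\|\pi-\bar\pi_r\|_{L^2(Q_r)}\lesssim r^{1/2+\gamma}X,\tag{2.3}$$
$$\|p-\bar p_r\|_{L^2L^{6/5}(Q_r)}\lesssim r^{3/2}X\Omega,\qquad Y(r)\lesssim X^2\Omega.\tag{2.4}$$

*Proof.* For concentric balls and $1<m<\infty$ we have
$$\|\Pi[F]-\overline{\Pi[F]}_r\|_{L^m(B_r)}\lesssim\sum_{\rho\ge r}(r/\rho)^{1+3/m}\|F\|_{L^m(B_\rho)},\tag{2.5}$$
$$\|\nabla\Pi[F]\|_{L^2(B_r)}\lesssim\|\operatorname{div}F\|_{L^2(B_{2r})}+r^{-1}\sum_{\rho\ge r}(r/\rho)^{5/2}\|F\|_{L^2(B_\rho)},\tag{2.6}$$
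$$\|\mathbb PF\|_{L^2(B_r)}\lesssim\sum_{\rho\ge r}(r/\rho)^{3/2}\|F\|_{L^2(B_\rho)}.\tag{2.7}$$
To see this, split $F$ with a cutoff that equals $1$ on $B_{3r/2}$ and is supported in $B_{2r}$. No splitting is needed if $r\ge1/2$. Apply the Calderón–Zygmund theorem to the near part. For the far part, the kernels of $\nabla\Pi$ and $\mathbb P$ are $O(|x|^{-4})$ and $O(|x|^{-3})$, respectively.

We apply these bounds at each time in $(t_0-r^2,t_0)$, with centre $x_z(t)$. Since $u$ and $g_k$ are divergence free, we may replace $\sigma_k$ by $\sigma_k-\sigma_k(x_z(t))$ in the definitions of $p_k$ and $\pi$. This difference is $O(\rho^\gamma)$ in $\ell^2$ on $B_\rho$. By (2.6), (2.7) and (2.2),
$$\|(\nabla p_k)_k\|_{L^2(Q_r)}\lesssim r^{1/2+\gamma}X+\sum_{\rho\ge r}(r/\rho)^{5/2}\rho^{1/2+\gamma}X(\rho)\lesssim r^{1/2+\gamma}X,$$
$$\|(\mathbb P(\mu_ku))_k\|_{L^2(Q_r)}\lesssim r\sum_{\rho\ge r}(r/\rho)^{3/2}\rho^{1/2}X(\rho)\lesssim r^{3/2}X .$$
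The sums converge because $\alpha+\gamma<2$ and $\alpha<1$. This proves the bounds for $h$, and hence for $g$, at every radius. Inserting the bound for $g$ into (2.5) and (2.7) produces the same two sums, and proves the bounds for $\pi$ and $f$.

For the pressure, write $p=-\Pi[u\otimes(u-\bar u_r)]$. Telescoping the means gives
$$\|u-\bar u_r\|_{L^2(t_0-r^2,t_0;L^3(B_\rho))}\lesssim\rho\sum_{r\le\rho'\le\rho}\omega(\rho').$$
Thus (2.5) with $m=6/5$ yields
$$\|p-\bar p_r\|_{L^2L^{6/5}(Q_r)}\lesssim r^{3/2}X\sum_{\rho\ge r}(r/\rho)^{2-\alpha}\sum_{r\le\rho'\le\rho}\omega(\rho')\lesssim r^{3/2}X\Omega .$$
By Hölder's inequality, $|u|^2-|\bar u_r|^2=(u-\bar u_r)\cdot(u+\bar u_r)$ obeys the same bound. Pairing with $\|u\|_{L^2L^6(Q_r)}\lesssim r^{1/2}X$ proves the estimate for $Y$. ∎

## 3. Removing the noise at all points simultaneously

Define the rescaled fields
$$v^{z,r}(s,y)=r\,u\big(t_0+r^2s,\ x_z(t_0+r^2s)+ry\big),\qquad P^{z,r}(s,y)=r^2p\big(t_0+r^2s,\ x_z(t_0+r^2s)+ry\big).$$
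For a symmetric matrix $A$, write $\Delta_A=A^{ij}\partial_i\partial_j$.

A *test family* is a set $\mathcal T$ of smooth functions on $(-\infty,0]\times\mathbb R^3$, either all nonnegative or all vector valued, with the following properties:

- they are supported in a common compact subset of $(-1,0]\times\{|y|<1\}$;
- they are bounded in $C^3$;
- for some $d$ and all $\varepsilon<1/2$, $\mathcal T$ contains an $\varepsilon$-net for the $C^2$ norm with at most $\varepsilon^{-d}$ elements.

The last two properties hold for a single function, and for a family depending smoothly on finitely many parameters in a compact convex set.

**Proposition 5.** Let $\mathcal T$ be a test family. Almost surely there is $r_{\mathcal T}>0$ such that the following holds for all $z\in Z_T$, $r\le r_{\mathcal T}$ and $\psi\in\mathcal T$. Put $v=v^{z,r}$, $P=P^{z,r}$, $A=a(x_0)$ and $X=X(z,r)$.

In the nonnegative case, for almost every $s\in(-1,0)$,
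$$\int|v|^2\psi(s)+2\nu\int_{-1}^s\!\!\int|\nabla v|^2\psi\le\int_{-1}^s\!\!\int\Big[|v|^2(\partial_s+\Delta_A)\psi+(|v|^2+2P)v\cdot\nabla\psi\Big]+r^{\gamma/2}X^2.\tag{3.1}$$

In the vector-valued case, for every $s\in(-1,0]$ with $t_0+r^2s<\tau$,
$$\Big|\int v\cdot\psi(s)-\int_{-1}^s\!\!\int\Big[v\cdot(\partial_s+\Delta_A)\psi+v\otimes v:\nabla\psi+P\operatorname{div}\psi\Big]\Big|\le r^{\gamma/2}X.\tag{3.2}$$

*Proof.* The path $x_z$ is not adapted. We first work with adapted paths and then approximate.

**Step 1: adapted moving test functions.** Fix deterministic $r=2^{-n}\le1/4$, $t'\ge r^2$, $x',b\in\mathbb T^3$ and $\psi'\in\mathcal T$. Set
$$c_k=\sigma_k(x'),\qquad \delta_k=\sigma_k-c_k,\qquad e_k=g_k-c_k\cdot\nabla u=\delta_k\cdot\nabla u-h_k,$$
$$\varphi(t,x)=\psi'\Big(\frac{t-t'}{r^2},\frac{x-b-\xi_t(x')}r\Big),\qquad0\le t\le t',$$
where $\varphi$ is periodized in $x$. It is adapted, vanishes at $t=0$, and satisfies
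$$d\varphi=\big(\dot\varphi+\tfrac12(c_k\cdot\nabla)^2\varphi\big)dt-c_k\cdot\nabla\varphi\,dW^k .$$
Here $\dot\varphi$ is $r^{-2}\partial_s\psi'$ evaluated at the same argument.

Suppose $\psi'\ge0$. By suitability, for each smooth $\chi\ge0$ the process $\int|u|^2\chi$ agrees at almost every time with $\int_0^t D(\chi)\,ds+\int_0^t G_k(\chi)\,dW^k$ minus an adapted, right-continuous, nondecreasing process.

Approximate $\varphi$ by finite sums $\sum_i\varphi(t,x_i)\chi_i(x)$ with smooth $\chi_i\ge0$, namely Riemann sums for a spatial mollification. These approximations converge in $C^2$, uniformly on bounded subsets of $C^3$. Apply Itô's product rule to each term. The nondecreasing processes contribute with a favourable sign because $\varphi\ge0$. In the limit, for almost every $t$,
$$\int|u|^2\varphi(t)\le\int_0^t\Big[D(\varphi)+\int|u|^2\big(\dot\varphi+\tfrac12(c_k\cdot\nabla)^2\varphi\big)-G_k(c_k\cdot\nabla\varphi)\Big]ds+M_t,$$
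where $M_t=-2\int_0^t(\int u\cdot e_k\,\varphi)\,dW^k$.

Now use (1.2) and the identity
$$\int(u\cdot g_k)\,c_k\cdot\nabla\varphi=\int(u\cdot e_k)\,c_k\cdot\nabla\varphi-\tfrac12\int|u|^2(c_k\cdot\nabla)^2\varphi .$$
We obtain
$$\int|u|^2\varphi(t)+2\nu\int_0^t\!\!\int|\nabla u|^2\varphi\le\int_0^t\!\!\int\Big[|u|^2(\dot\varphi+\Delta_{a(x')}\varphi)+(|u|^2+2p)u\cdot\nabla\varphi+R\Big]+M_t,\tag{3.3}$$
$$R=\big[\kappa\pi u+(2-\kappa)(u\cdot e_k)c_k-\kappa(u\cdot g_k)\delta_k\big]\cdot\nabla\varphi+\big[\kappa f\cdot u-(2-\kappa)g_k\cdot h_k-(1-\kappa)|h|^2\big]\varphi .$$

For vector-valued $\psi'$, the same product rule applied to (1.1) gives, for all $t\le t'$ with $t<\tau$,
$$\int u\cdot\varphi(t)=\int_0^t\!\!\int\Big[u\cdot(\dot\varphi+\Delta_{a(x')}\varphi)+u\otimes u:\nabla\varphi+p\operatorname{div}\varphi+R'\Big]+M'_t.\tag{3.4}$$
Here $M'_t=-\int_0^t(\int e_k\cdot\varphi)\,dW^k$ and
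$$R'=\tfrac\kappa2\big[\pi\operatorname{div}\varphi+f\cdot\varphi-g_k\cdot(\delta_k\cdot\nabla)\varphi\big]+(1-\tfrac\kappa2)\,e_k\cdot(c_k\cdot\nabla)\varphi .$$

**Step 2: a union bound.** Fix an integer $J\ge20/\gamma$. For each $n$, let $t'\in[r^2,T+1]$, $x'$, $b$ and $\psi'$ range over deterministic $r^J$-nets. There are at most $2^{Cn}$ choices.

A continuous local martingale $\mathcal M$ starting at zero satisfies
$$\Pr\big(\exists t:\ |\mathcal M_t|\ge n\beta,\ \langle\mathcal M\rangle_t\le\beta^2\big)\le2e^{-n^2/2}.$$
Apply this to all the martingales $M$ or $M'$, with $\beta=2^{-j}$ and $0\le j\le4n$. By Borel–Cantelli, almost surely, for all large $n$, all choices in the nets and all $t\le t'$,
$$\langle\mathcal M\rangle_t\le1\quad\Longrightarrow\quad|\mathcal M_t|\le n\big(2\langle\mathcal M\rangle_t^{1/2}+r^4\big).\tag{3.5}$$
We may assume that (2.1) and the countably many relations (3.3) or (3.4) hold as well. The rest of the proof is pathwise.

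**Step 3: arbitrary points.** Given $z$ and $\psi$, choose net points $t'\ge t_0$, $x'$, $b$, $\psi'$ within $2r^J$ of $t_0$, $x_0$, $x_0-\xi_{t_0}(x_0)$, $\psi$, respectively. By (2.1),
$$\sup_{t\le T}|b+\xi_t(x')-x_z(t)|\le Kr^{J\gamma/2}.$$
For small $r$, uniformly in $z$ and $\psi$, this has two consequences.

First, for $t<t_0$ the function $\varphi$ vanishes outside $Q_r(z)$.

Second, consider the terms of (3.3) and (3.4) other than $R,R',M,M'$. Replacing $\varphi$ by $\psi\big((t-t_0)/r^2,(x-x_z(t))/r\big)$ and $a(x')$ by $A$ changes them by at most $Kr^5$. This uses only the global energy bounds, which also give $u\in L^{10/3}$ and $p\in L^{5/3}$ in space-time.

By (2.1), $|x-x'|\le r^{3/4}$ on $Q_r(z)$ for small $r$. Hence $|\delta|_{\ell^2}\lesssim r^{3\gamma/4}$ there, and Lemma 4 gives
$$\|e\|_{L^2(Q_r)}\lesssim r^{1/2+3\gamma/4}X .$$
We also have $\|u\|_{L^2(Q_r)}\le r^{3/2}X$ and $|\nabla\varphi|\lesssim r^{-1}$. In the spatial integrals of $R$ and $R'$ we may replace $\pi$ by $\pi-\bar\pi_r$. The Cauchy–Schwarz inequality and (2.3) now give, for $t\le t_0$,
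$$\Big|\int_0^t\!\!\int R\Big|+\langle M\rangle_t^{1/2}\lesssim r^{1+3\gamma/4}X^2,\qquad \Big|\int_0^t\!\!\int R'\Big|+\langle M'\rangle_t^{1/2}\lesssim r^{2+3\gamma/4}X.$$
By (2.2), the right sides tend to zero uniformly in $z$. So (3.5) applies.

Rescaling divides (3.3) by $r$ and (3.4) by $r^2$. Since $X\ge r$, the total errors are then at most $Knr^{3\gamma/4}X^2$ and $Knr^{3\gamma/4}X$. For large $n$ we have $Knr^{3\gamma/4}\le r^{\gamma/2}$. ∎

## 4. Pathwise ε-regularity

**Proposition 6.** There are deterministic constants $\theta\in(0,1)$ dyadic, $C_1$, and $0<\varepsilon_1\le\varepsilon_0\le1$, and an almost surely positive dyadic radius $r_0$, such that the following hold for all $z\in Z_T$ and $r\le r_0$.

**(a)** We have
$$X(\theta r)\le\tfrac12\theta^{1-2\eta}X(r)+CY(r)^{1/2}\le\big(\tfrac12\theta^{1-2\eta}+C_1\Omega(r)^{1/2}\big)X(r).$$

**(b)** If $X(z,r)\le\varepsilon_0$ and $x_0$ is a Lebesgue point of $u(t_0)$, then $|u(z)|\le C/r$.

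**(c)** If $X(z,r)\le\varepsilon_1$, then $z$ is regular.

**(d)** For each $L$ there are $\varepsilon>0$ and a dyadic $\lambda\le1$, depending only on $L$ and the deterministic constants, such that
$$X(z,r)\le L,\quad r^{-3}\int_{Q_r(z)}|u|^2\le\varepsilon\quad\Longrightarrow\quad X(z,\lambda r)\le\varepsilon_1 .$$

*Proof.* Let $H_A(t,y)$ be the heat kernel of $\Delta_A$, where $\nu I\le A\le I$. Fix a smooth cutoff $0\le\zeta\le1$ with compact support in $(-1,0]\times\{|y|<1\}$, equal to $1$ on $[-\frac14,0]\times\{|y|\le\frac12\}$.

**(a)** Use the test family
$$\psi=\beta^2H_A(\beta^2-s,y)\,\zeta(s,y),\qquad\theta\le\beta\le\tfrac12,\quad \nu I\le A\le I .$$
With constants independent of $\theta$,
$$\psi\gtrsim\beta^{-1}\ \text{ on }(-\beta^2,0)\times B_\beta,\qquad|(\partial_s+\Delta_A)\psi|\lesssim\beta^2,\qquad|\nabla\psi|\lesssim\beta^{-2}.$$
Since $\operatorname{div}v=0$, we may subtract any function of time from $|v|^2+2P$ in (3.1). For dyadic $\beta$ this gives
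$$N(\beta r)\lesssim\beta N(r)+\theta^{-1}Y(r)^{1/2}+r^{\gamma/4}X(r).$$
In the maximum defining $X(\theta r)$, the radii $\rho\ge r$ contribute $\theta^\alpha X(r)$. The other radii are controlled by the last inequality. Therefore
$$X(\theta r)\le C_0\big(\theta^\alpha+r^{\gamma/4}\big)X(r)+C_0\theta^{-1}Y(r)^{1/2},$$
with $C_0$ independent of $\theta$. Choose $\theta$ so that $C_0\theta^\eta\le1/4$, and then choose $r_0$ small. The second inequality in (a) follows from (2.4).

**(b)** Since $\Omega\lesssim X$, we can choose $\varepsilon_0$ so that $X(r)\le\varepsilon_0$ implies $X(\theta r)\le\theta^{1-2\eta}X(r)$. Iteration and (2.2) give
$$X(\rho)\lesssim(\rho/r)^{1-2\eta}\qquad(\rho\le r).\tag{4.1}$$

We may assume $t_0<\tau$. Put $U(s,y)=u(t_0+s,x_z(t_0+s)+y)$. For scalar $\Psi$ define the vector
$$\mathcal I(\Psi)=\int U\Psi(0,y)\,dy-\int_{-\infty}^0\!\int U\,(\partial_s+\Delta_A)\Psi .$$
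Consider the functions
$$H_A(1-s,y)\zeta(s,y)\qquad\text{and}\qquad H_A(\beta-s,y)\big(\zeta(s,y)-\zeta(4s,2y)\big),\quad0\le\beta\le1 .$$
Multiplied by the coordinate vectors, they form a test family, because the difference of cutoffs vanishes near the origin. If $\psi$ is one of these functions, then (3.2) and (2.4) give, after decreasing $r_0$,
$$\big|\mathcal I\big(\rho^{-3}\psi(s/\rho^2,y/\rho)\big)\big|\lesssim\rho^{-1}\big(X(\rho)^2+\rho^{\gamma/2}X(\rho)\big).\tag{4.2}$$

Let $\zeta_\rho(s,y)=\zeta(s/\rho^2,y/\rho)$. For dyadic $\rho_*<r$ take $\Psi=H_A(\rho_*^2-s,y)\zeta_r$, and decompose
$$\zeta_r=\zeta_{\rho_*}+\sum_{\rho_*<\rho\le r}(\zeta_\rho-\zeta_{\rho/2}).$$
Each resulting piece of $\Psi$ has the form in (4.2). By (4.1),
$$|\mathcal I(\Psi)|\lesssim r^{-1}\sum_{\rho\le r}\big((\rho/r)^{1-4\eta}+(\rho/r)^{\gamma/2-2\eta}\big)\lesssim r^{-1}.$$
Also $|(\partial_s+\Delta_A)\Psi|\lesssim r^{-5}$, so the space-time integral in $\mathcal I(\Psi)$ is $O(r^{-1})$. As $\rho_*\to0$, the first integral tends to $u(z)$.

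**(c)** We claim that for $\rho\le1/8$,
$$\limsup_{z'\to z}N(z',\rho)\lesssim N(z,2\rho).$$
Indeed, $x_{z'}\to x_z$ uniformly. So the part of $Q_\rho(z')$ before time $t_0$ eventually lies in $Q_{2\rho}(z)$. The integral of $|\nabla u|^2$ over the remaining part tends to zero. For the kinetic energy, suitability gives
$$\operatorname*{ess\,lim}_{t\downarrow t_0}\int|u|^2\chi\le\operatorname*{ess\,lim}_{t\uparrow t_0}\int|u|^2\chi .$$
Take $0\le\chi\le1$ equal to $1$ on $B_{3\rho/2}(x_0)$ and supported in $B_{7\rho/4}(x_0)$. Such a cutoff can always be chosen from a fixed countable set. This proves the claim.

The radii $\rho>1/8$ contribute at most $Kr^\alpha$ to $X(z',r)$. Hence
$$\limsup_{z'\to z}X(z',r)\le CX(z,r)+Kr^\alpha .$$
Choose $\varepsilon_1$ and $r_0$ so that the right side is less than $\varepsilon_0$. Then (b) bounds $u$ almost everywhere near $z$.

**(d)** For $\rho\le r$, interpolation gives
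$$\omega(\rho)^2\lesssim\rho^{-2}\|u\|_{L^2(Q_r)}\|\nabla u\|_{L^2(Q_r)}\le(r/\rho)^2\varepsilon^{1/2}L .$$
Consequently,
$$\Omega(\theta^jr)\le C\theta^jL+C\theta^{-j}\varepsilon^{1/4}L^{1/2}.$$
Choose $j_0$ so that the first term is at most $\frac12(4C_1)^{-2}$ for $j\ge j_0$. Next choose $j_1>j_0$ with $(3/4)^{j_1-j_0}\theta^{-j_0/2}L\le\varepsilon_1$. Finally choose $\varepsilon$ so that the second term is at most $\frac12(4C_1)^{-2}$ for $j\le j_1$.

By (2.2), $X(\theta^{j_0}r)\le\theta^{-j_0/2}L$. By (a), each step from $j_0$ to $j_1$ multiplies $X$ by at most $3/4$. Take $\lambda=\theta^{j_1}$. ∎

## 5. Proof of Theorem 1(b)

**Step 1: a series that diverges at every singular point.** Let $z\in S\cap Z_T$. By Proposition 6(c), $X(z,\theta^nr_0)>\varepsilon_1$ for all $n$. By Proposition 6(a) and the arithmetic–geometric mean inequality,
$$\Big(\frac{\varepsilon_1}{X(z,r_0)}\Big)^{1/n}\le\frac12+\frac{C_1}n\sum_{j<n}\Omega(z,\theta^jr_0)^{1/2}.$$
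The left side tends to $1$. Moreover, $\sum_{j\le n}\Omega(z,2^{-j})\le2\sum_{j\le n}\omega(z,2^{-j})$. Two applications of the Cauchy–Schwarz inequality therefore give $c>0$ such that
$$\sum_{j\le n}\omega(z,2^{-j})^2\ge cn\quad\text{for all large }n.$$
The weights $1/(\ell\Lambda^2)(2^{-j})$ are nonincreasing and comparable to $1/(j\log j)$ for large $j$. Summation by parts yields
$$\Sigma(z):=\sum_r\frac{\omega(z,r)^2}{\ell(r)\Lambda(r)^2}=\infty\qquad(z\in S\cap Z_T).\tag{5.1}$$

**Step 2: the displacement of the cylinders.** Define
$$V_t=1+\sup_{\rho}\ \sup_{0\le s\le\rho^2}\frac{\|\xi_{t+s}-\xi_t\|_\infty}{\rho\Lambda(\rho)}.$$
Brownian scaling and Fernique's theorem give
$$\Pr(V_0>1+\beta)\le C\sum_{j\ge0}\ell(2^{-j})^{-c\beta^2},$$
so $\mathbb EV_0<\infty$.

The variable $V_t$ has the same law as $V_0$ and is independent of $\mathcal F_t$. Let $\tau_n$ be the first time at which $\int_0^t\|\nabla u\|_2^2$ reaches $n$. Since $1_{\{t<\tau_n\}}\|\nabla u(t)\|_2^2$ is adapted,
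$$\mathbb E\int_0^{T\wedge\tau_n}V_t\|\nabla u(t)\|_2^2\,dt\le n\,\mathbb EV_0 .$$
Thus, almost surely,
$$\int_0^TV_t\|\nabla u(t)\|_2^2\,dt<\infty.\tag{5.2}$$

**Step 3: a Carleson measure.** Fix a sample for which (5.1) and (5.2) hold. Suppose that a compact subset of $S\cap Z_T$ has positive $\mathcal P^\Phi$ measure. The gauge $\Phi$ is increasing, and $\Phi(\beta r)\le\beta\Phi(r)$ for $\beta\ge1$. Frostman's lemma [14] gives a nonzero finite measure $\mathfrak m$ on this set for which every ordinary cylinder of radius $R>0$ has mass at most $C\Phi(R)$.

Let $F_t(x,r)$ be the mean of $|\nabla u(t)|^{3/2}$ over $B_r(x)$. The Sobolev–Poincaré inequality for $W^{1,3/2}\subset L^3$ gives
$$\omega(z,r)^2\lesssim r^2\int_{t_0-r^2}^{t_0}F_t(x_z(t),r)^{4/3}dt .$$
Consequently,
$$\int\Sigma\,d\mathfrak m\lesssim\int_0^T\!\!\int F_t^{4/3}\,d\mathfrak c_t\,dt,\tag{5.3}$$
where $\mathfrak c_t$ is the following measure on pairs $(x,r)$:
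$$\mathfrak c_t(E)=\sum_r\frac{r^2}{\ell(r)\Lambda(r)^2}\,\mathfrak m\big\{z:\ t<t_0<t+r^2,\ (x_z(t),r)\in E\big\}.$$

If $t<t_0<t+\rho^2$ and $x_z(t)\in B_\rho(y)$, then $|x_0-y|\le V_t\Lambda(\rho)\rho$. It follows that
$$\mathfrak c_t\big(B_\rho(y)\times(0,\rho]\big)\lesssim\frac{\rho^2}{\ell(\rho)\Lambda(\rho)^2}\,V_t\Lambda(\rho)\Phi(\rho)=V_t\rho^3 .$$

We use Carleson's embedding theorem together with the maximal theorem [19, Chapter II, §2]. They state that if a measure $\mathfrak c$ gives mass at most $V\rho^3$ to every such box, then ball averaging maps $L^{4/3}(\mathbb T^3)$ into $L^{4/3}(\mathfrak c)$ with norm at most $CV^{3/4}$. Hence
$$\int F_t^{4/3}d\mathfrak c_t\lesssim V_t\|\nabla u(t)\|_2^2 .$$
By (5.2) and (5.3), $\int\Sigma\,d\mathfrak m<\infty$. This contradicts (5.1). Since $S$ is a countable union of compact sets, each contained in some $Z_T$, Theorem 1(b) follows. ∎

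## 6. Proof of Theorem 2

Fix a countable set $\mathcal D\subset C_c^\infty(\mathbb R^3;\mathbb R^3)$ that contains a $C^2$-dense subset of $C_c^\infty(B_R)$ for each $R=4,8,16,\dots$. We work on the event where, for all $T$, (2.1) and Proposition 6 hold, and Proposition 5 holds for each of the functions
$$\zeta(s,0)\chi(Ry),\qquad\chi\in\mathcal D\cap C_c^\infty(B_R).\tag{6.1}$$
This event has probability one and does not depend on $t_0,t_1,q,m$. Fix a sample in it, and take $T$ with $1/T<t_1<t_0<T$.

By Besov embedding we may assume $m=q\ge4$. Write $\mathsf B=B^{3/q-1}_{q,q}$. By weak continuity, $\|u(t)\|_{\mathsf B}\le M$ for some $M$ and every $t\in(t_1,t_0)$.

For $\chi\in C_c^\infty(\mathbb R^3)$ put $\chi_\beta=\beta^{-3}\chi(\cdot/\beta)$. We use the standard estimates
$$\|\chi_\beta*F\|_{L^q}\le C_\chi\beta^{3/q-1}\|F\|_{\mathsf B},\qquad\|\chi_\beta*F\|_\infty\le C_\chi\beta^{-1}\|F\|_{\mathsf B}\qquad(0<\beta\le1).\tag{6.2}$$
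Smooth functions are dense in $\mathsf B$, so for each $F\in\mathsf B$,
$$\beta\|\chi_\beta*F\|_\infty\to0\qquad(\beta\to0).\tag{6.3}$$

**Step 1: the scaled energies are bounded.** Let $\|F\|_{\mathsf B}\le M$, and let $F^*$ be the maximal function of $1_{B_{2\rho}}|\nabla F|$. Comparing $F$ with its mollification and using (6.2) gives
$$|F|\lesssim\beta F^*+M/\beta\quad\text{on }B_\rho,\qquad0<\beta\le\rho/2 .$$
Optimizing in $\beta$, as in Hedberg's argument, gives $|F|^2\lesssim MF^*+M^2\rho^{-2}$. Therefore
$$\big\||F|^2\big\|_{L^2(B_\rho)}\lesssim M\|\nabla F\|_{L^2(B_{2\rho})}+M^2\rho^{-1/2}.$$

Let $z'$ have time coordinate in $[(t_0+t_1)/2,t_0]$, and let $r^2<(t_0-t_1)/2$. The last estimate, (2.5) with $m=2$, and (2.2) give
$$\big\||u|^2\big\|_{L^2(Q_r)}+\|p-\bar p_r\|_{L^2(Q_r)}\lesssim r^{1/2}\big(MX(r)+M^2\big).$$
By Hölder's inequality, $Y(r)\lesssim(MX(r)+M^2)^{3/2}$. Proposition 6(a) and Young's inequality then give $X(\theta r)\le\frac34X(r)+C_M$ for small $r$. Iterating, we find $L<\infty$ such that
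$$X(z',r)\le L\quad\text{for all such }z'\text{ and all }r.\tag{6.4}$$
Let $\varepsilon,\lambda$ be the constants of Proposition 6(d) for this $L$.

**Step 2: a deterministic blow-up limit.** Suppose that $z=(t_0,x_0)$ is singular. Put $r_n=2^{-n}$, $v_n=v^{z,r_n}$, $P_n=P^{z,r_n}$ and $A=a(x_0)$. By Proposition 6(c) and (d), for large $n$,
$$\int_{-1}^0\!\int_{B_1}|v_n|^2>\varepsilon.\tag{6.5}$$

For $R=4,8,\dots$ and large $n$, (6.4) gives
$$\|v_n\|_{L^\infty L^2}+\|\nabla v_n\|_{L^2}\le LR^{1/2}\quad\text{on }(-4,0)\times B_R.\tag{6.6}$$
By (2.4), $P_n$ minus its mean over $B_R$ is bounded in $L^2L^{6/5}$ on the same set.

Apply (3.2) at radius $Rr_n$ to the functions (6.1). For $\chi\in\mathcal D$, uniformly in $-4<s_1<s_2<0$,
$$\int\big(v_n(s_2)-v_n(s_1)\big)\cdot\chi=\int_{s_1}^{s_2}\!\!\int\big[v_n\cdot\Delta_A\chi+v_n\otimes v_n:\nabla\chi+P_n\operatorname{div}\chi\big]+o(1).\tag{6.7}$$
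The integral on the right is bounded by $C_{\chi,L}|s_2-s_1|^{1/2}$.

By the Arzelà–Ascoli argument, a subsequence satisfies $v_n(s)\rightharpoonup v(s)$ in $L^2_{\rm loc}$ for every $s\in(-4,0)$, and $v$ is weakly continuous. The gradient bound controls the error of spatial mollification, so $v_n\to v$ strongly in $L^2((-4,0)\times B_R)$ for every $R$.

Thus $v$ satisfies (6.6), and $v\not\equiv0$ on $(-1,0)\times B_1$ by (6.5). Approximating divergence-free test fields by elements of $\mathcal D$ in (6.7), we find that $w=\operatorname{curl}v$ solves
$$\partial_sw-\Delta_Aw=w\cdot\nabla v-v\cdot\nabla w\tag{6.8}$$
in the sense of distributions.

Next, let $F\in\mathsf B$ be a weak limit of $u(t)$ along a sequence $t\uparrow t_0$. For fixed $n$, along the corresponding sequence $s_2\uparrow0$,
$$\int v_n(s_2)\cdot\chi\to r_n\int F(x_0+r_ny)\cdot\chi(y)\,dy .$$
By (6.3), this limit tends to zero as $n\to\infty$. Hence (6.7) gives $|\int v(s)\cdot\chi|\le C_{\chi,L}|s|^{1/2}$, and so
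$$v(s)\rightharpoonup0\quad\text{as }s\uparrow0.\tag{6.9}$$

**Step 3: ε-regularity for the limit.** For $s'\in[-4,0]$ and $y'\in\mathbb R^3$ put
$$z_n'=\big(t_0+r_n^2s',\ x_z(t_0+r_n^2s')+r_ny'\big).$$
For bounded $y'$ and large $n$, its spatial coordinate lies within $r_n^{1/2}$ of $x_0$. The difference $x_{z_n'}(t)-x_z(t)-r_ny'$ is a rectangular increment of $\xi$. By (2.1),
$$\sup_{t_0-4r_n^2\le t\le t_0}|x_{z_n'}(t)-x_z(t)-r_ny'|\le Kr_n^{1-\gamma/8}r_n^{\gamma/4}=o(r_n),\tag{6.10}$$
uniformly in $s'$ and bounded $y'$. Thus nearby cylinders become straight in the rescaled coordinates.

Taking $s'=0$ and the radius $2r_n$ in (6.4), we obtain
$$\sup_{y'\in\mathbb R^3}\int_{-4}^0\!\int_{B_1(y')}|\nabla v|^2\le2L^2.\tag{6.11}$$

We also claim that, for $s_0\in[-2,0]$, $y_0\in\mathbb R^3$ and dyadic $\rho\le1$,
$$\rho^{-3}\int_{s_0-2\rho^2}^{s_0}\!\int_{B_{3\rho}(y_0)}|v|^2<\varepsilon\quad\Longrightarrow\quad|v|\le\frac C{\lambda\rho}\ \text{ a.e. on }(s_0-\rho^2,s_0)\times B_\rho(y_0).\tag{6.12}$$
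Indeed, the hypothesis holds for $v_n$ when $n$ is large. Let $(s',y')$ lie in the smaller cylinder. By (6.10), the rescaled image of $Q_{\rho r_n}(z_n')$ lies in the larger one. Proposition 6(d) and (b) give $|v_n(s',y')|\le C/(\lambda\rho)$ almost everywhere, and this bound passes to the limit.

**Step 4: boundedness near spatial infinity.** Let $\chi$ be a standard mollifier. By (6.2), scaling and Fatou's lemma, $\chi_\beta*v\in L^q((-4,0)\times\mathbb R^3)$ for each $\beta\in(0,1)$. Its $L^2$ norm on $(-4,0)\times B_3(y_0)$ therefore tends to zero as $|y_0|\to\infty$.

By (6.11), the $L^2$ norm of $v-\chi_\beta*v$ on that set is at most $C\beta L$. Hence
$$\int_{-4}^0\!\int_{B_3(y_0)}|v|^2\to0\qquad(|y_0|\to\infty).$$
By (6.12), $v$ is bounded on $(-2,0)\times\{|y|>R_0\}$ for some $R_0$.

**Step 5: backward uniqueness.** We use three deterministic results.

- *Interior regularity* [18]. If $v$ is a bounded divergence-free solution of (6.8) in a cylinder and $\nabla v\in L^2$, then its spatial derivatives are bounded in smaller cylinders with the same top. The bounds depend only on these two norms and the cylinders. The proof uses heat-potential estimates for (6.8) and the equation $-\Delta v=\operatorname{curl}w$, so it applies to $\Delta_A$.
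- *Backward uniqueness* [11, Theorem 5.1]. Let $w$ be bounded on $(-1,0)\times\mathcal H$, where $\mathcal H$ is a half-space. Suppose that $\partial_sw$ and $\nabla^2w$ are square integrable on bounded subsets, that $w(0)=0$, and that
$$|\partial_sw-\Delta_Aw|\le C(|w|+|\nabla w|).\tag{6.13}$$
Then $w=0$.
- *Unique continuation* [11, Theorem 4.1]. Suppose that $w$ has the same regularity and satisfies (6.13) in $(s_1,s_0)\times B_R(y_0)$. If $w$ vanishes near $(s_0,y_0)$, then $w(s_0)=0$ on $B_R(y_0)$.

The last two results are stated in [11] for $A=I$. A linear change of variables gives the versions above.

By Step 4, (6.11) and interior regularity, $v$ and its spatial derivatives are bounded on $(-1,0)\times\{|y|>R_0+1\}$. There $w$ is Lipschitz in time and satisfies (6.13), and $w(0)=0$ by (6.9). Backward uniqueness gives
$$w=0\quad\text{on }(-1,0)\times\{y_1>R_0+1\}.$$

Let $s_0\in(-1,0)$ be a Lebesgue point of the integrable function $s\mapsto\|v(s)\|^2_{L^6(B_{R_0+4})}$. By Hölder's inequality, the left side of the hypothesis of (6.12) is $O(\rho)$, uniformly for $|y_0|\le R_0+1$. Thus $v$ is bounded on $(s_0-\rho^2,s_0)\times\mathbb R^3$ for some $\rho>0$. Interior regularity and unique continuation give $w(s_0)=0$ on $\mathbb R^3$.

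So $v(s_0)$ is harmonic. By (6.6), $\int_{B_R}|v(s_0)|^2\le L^2R$ for arbitrarily large $R$, which forces $v(s_0)=0$. This holds for almost every $s_0\in(-1,0)$, contradicting Step 2. ∎

## 7. Existence and the blow-up criterion

We first record the global energy estimate. Take $\chi=1$ in (1.2), and use $\int g_k\cdot h_k=-\int g_k\cdot\mu_ku$ and $\|g\|_2\lesssim\|u\|_{H^1}$. This gives
$$D(1)\le-\nu\|\nabla u\|_2^2+C\|u\|_2^2,\qquad G_k(1)=-2\int u\cdot\mu_ku .\tag{7.1}$$
Suppose that the energy identity holds and that the initial $L^2$ norm is bounded. Then the Burkholder–Davis–Gundy and Gronwall inequalities bound all moments of
$$E_T(u)=\sup_{t\le T}\|u(t)\|_2^2+\int_0^T\|\nabla u\|_2^2 .$$

### Proof of Theorem 1(a)

We use the retarded mollification of [6]. Replace $\operatorname{div}(u\otimes u)$ in (1.1) by $b_n\cdot\nabla u_n$. Here $b_n(t)$ is the spatial mollification of $u_n(t-1/n)$ at scale $1/n$, and $b_n(t)=0$ for $t<1/n$.

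On each interval $[j/n,(j+1)/n]$ this is a coercive linear equation. Its coefficient $b_n$ is divergence free, pathwise bounded and $\mathcal F_{j/n}$-measurable. After localizing on the size of $b_n$, the variational theory [15] gives a unique adapted solution with paths in $C_tL^2\cap L^2_tH^1$.

Itô's formula gives the local energy identity for $u_n$, with $(|u|^2+2p)u$ in (1.2) replaced by
$$|u_n|^2b_n-2\Pi[u_n\otimes b_n]\,u_n .$$
By (7.1), the moments of $E_T(u_n)$ are bounded uniformly in $n$. The equation and Kolmogorov's criterion then bound the expectation of the $C^{1/4}([0,T];H^{-3})$ norm of $u_n$.

Hence the laws of $(u_n,W,(E_T(u_n))_{T\in\mathbb N})$ are tight in
$$\big(C([0,\infty);H^{-4})\cap L^2_{\rm loc}([0,\infty);L^2)\big)\times C([0,\infty))^{\mathbb N}\times\mathbb R^{\mathbb N}.$$
By Skorokhod's theorem we may assume that a subsequence converges almost surely. Denote the first two components of the limit by $(u,W)$. Independence of future increments passes to the limit, so $W$ is a family of Brownian motions for the usual augmentation of the filtration generated by $(u,W)$.

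Almost surely the energies are bounded in $n$. On finite time intervals we therefore have:

- $u_n\to u$ and $b_n\to u$ strongly in $L^3$;
- the approximate pressures converge to $p$ in $L^{3/2}$;
- the fields corresponding to $(p_k)$ and $(\mathbb P(\mu_ku))$ converge strongly in $L^2(\ell^2)$;
- the fields corresponding to $\nabla u$, $g$, $h$, $\pi$ and $f$ converge weakly in $L^2$.

Multiply the local energy identity by a nonnegative test function of time. In (1.2), write
$$\int g_k\cdot h_k\,\chi=-\int p_k\,g_k\cdot\nabla\chi-\int g_k\cdot\mathbb P(\mu_ku)\,\chi .$$
Then every term converges, except possibly $-2a^{ij}\partial_iu\cdot\partial_ju\,\chi$ and $-(1-\kappa)|h|^2\chi$. These two are weakly upper semicontinuous, which is the required direction.

For the stochastic integrals, write
$$G_k(\chi)=\int\big[|u|^2\sigma_k\cdot\nabla\chi-2p_k\,u\cdot\nabla\chi-2u\cdot\mathbb P(\mu_ku)\chi\big].$$
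This expression contains no derivative of $u$, so it converges almost surely in $L^2(0,T;\ell^2)$. The same is true of the noise coefficients in the weak form of (1.1). By [9, Lemma 2.1], such convergence of the integrands, together with convergence of the driving Brownian motions, implies convergence of the stochastic integrals in probability in $L^2(0,T)$.

Thus $u$ satisfies (1.1) and the local energy inequality. It is weakly continuous because it belongs to $C_tH^{-4}\cap L^\infty_tL^2$. ∎

### Proof of Corollary 3

We use two results of Agresti and Veraar.

- By [3, Theorem 2.4], the maximal solution is locally Hölder continuous on $(0,\tau)\times\mathbb T^3$ and belongs to $L^2_{\rm loc}((0,\tau);H^1)$.
- By [3, Theorem 2.9], for suitable exponents with $2/p_0+3/q_0=1$ and every $t_*>0$, its $L^{p_0}(t_*,\tau;L^{q_0})$ norm is almost surely infinite on $\{t_*<\tau<\infty\}$. In particular, it is unbounded near a finite maximal time.

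Fix a rational $t_*>0$. Restart the solution at $t_*$ on the event $\{\tau>t_*,\ \|u(t_*)\|_2\le n\}$, and give it lifetime zero off this event. Itô's formula, localized by stopping times, gives the local energy identity before $\tau$. By (7.1) and Fatou's lemma, the energy is finite up to $\tau\wedge T$ for every $T$.

Extend the solution by zero from time $\tau$ on. For $\chi\ge0$, this only adds a downward jump to $\int|u|^2\chi$. The extension is therefore a suitable solution.

Suppose $\tau<\infty$ and one of the stated norms stays bounded as $t\uparrow\tau$. By Theorem 2 and compactness of $\mathbb T^3$, the solution is bounded near $\{\tau\}\times\mathbb T^3$. By the second result above, this happens with probability zero. A countable union over $t_*$ and $n$ completes the proof. ∎

## References

1. A. Agresti, *Fractal dimension of singular times for SPDEs: Energy bounds, criticality, and weak-strong uniqueness*, arXiv:2602.21981.
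2. A. Agresti, *On the absence of blow-up in the 3D Navier–Stokes equations with transport noise*, arXiv:2607.15140.
3. A. Agresti, M. Veraar, *Stochastic Navier–Stokes equations for turbulent flows in critical spaces*, Comm. Math. Phys. 405 (2024); arXiv:2107.03953.
4. A. Agresti, M. Veraar, *Nonlinear SPDEs and maximal regularity: an extended survey*, arXiv:2501.18561.
5. D. Albritton, *Blow-up criteria for the Navier–Stokes equations in non-endpoint critical Besov spaces*, Anal. PDE 11 (2018).
6. L. Caffarelli, R. Kohn, L. Nirenberg, *Partial regularity of suitable weak solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 35 (1982).
7. W. Chen, Z. Dong, *Martingale suitable weak solutions of 3-D stochastic Navier–Stokes equations with vorticity bounds*, arXiv:2402.11482.
8. H. J. Choe, J. L. Lewis, *On the singular set in the Navier–Stokes equations*, J. Funct. Anal. 175 (2000).
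9. A. Debussche, N. Glatt-Holtz, R. Temam, *Local martingale and pathwise solutions for an abstract fluids model*, Physica D 240 (2011).
10. G. Del Sarto, M. Hieber, T. Zöchling, *Noise-driven free boundaries in the compressible Navier–Stokes equations*, arXiv:2605.07953.
11. L. Escauriaza, G. Seregin, V. Šverák, *$L_{3,\infty}$-solutions of Navier–Stokes equations and backward uniqueness*, Russian Math. Surveys 58 (2003).
12. F. Flandoli, M. Romito, *Partial regularity for the stochastic Navier–Stokes equations*, Trans. Amer. Math. Soc. 354 (2002).
13. I. Gallagher, G. Koch, F. Planchon, *Blow-up of critical Besov norms at a potential Navier–Stokes singularity*, Comm. Math. Phys. 343 (2016).
14. J. D. Howroyd, *On dimension and on the existence of sets of finite positive Hausdorff measure*, Proc. London Math. Soc. 70 (1995).
15. N. V. Krylov, B. L. Rozovskii, *Stochastic evolution equations*, J. Soviet Math. 16 (1981).
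16. Z. Lei, X. Ren, *Quantitative partial regularity of the Navier–Stokes equations and applications*, arXiv:2210.01783.
17. G. Seregin, D. Zhou, *Regularity of solutions to the Navier–Stokes equations in $\dot B^{-1}_{\infty,\infty}$*, arXiv:1802.03600.
18. J. Serrin, *On the interior regularity of weak solutions of the Navier–Stokes equations*, Arch. Rational Mech. Anal. 9 (1962).
19. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
20. A. Vasseur, *Higher derivatives estimate for the 3D Navier–Stokes equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 27 (2010).
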